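\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand\E{\mathbb E}
\newcommand\pr{\mathbb P}
\newcommand\RR{\mathbb R}
\newcommand\one{\mathbf 1}
\newcommand\eps{\varepsilon}
\newcommand\dd{\,\mathrm d}
\newcommand\dc{d_{k,\mathrm{cond}}}
\newcommand\dk{d_{k,\mathrm{col}}}
\newcommand\cA{\mathcal A}
\newcommand\cC{\mathcal C}
\newcommand\cD{\mathcal D}
\newcommand\cH{\mathcal H}
\newcommand\cK{\mathcal K}
\newcommand\cV{\mathcal V}
\newcommand\TT{\mathsf T}
\newcommand\PD{\mathrm{PD}}
\newcommand\Po{\mathrm{Po}}
\newcommand\fr{\mathrm{fr}}
\newcommand\av[1]{\left\langle #1\right\rangle}
\newcommand\whp{w.h.p.}

\begin{document}

\title{The condensed phase in random graph coloring}
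\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The cavity method predicts that between the condensation threshold and the colorability threshold nearly all $k$-colorings of $G(n,d/n)$ lie in a bounded number of clusters, whose relative sizes follow a Poisson--Dirichlet law. Bapst, Coja-Oghlan, Hetterich, Ra\ss mann and Vilenchik located the condensation threshold for large $k$. Here we study what lies beyond it. For every $k\geq3$ we prove that the two thresholds are distinct. We also prove that for every $d$ below the colorability threshold the overlaps of uniformly random $k$-colorings converge in distribution to an ultrametric array that satisfies the Ghirlanda--Guerra identities. The model is not perturbed in any way. For large $k$ we deduce the Poisson--Dirichlet law for the cluster sizes throughout the condensed phase.
\end{abstract}

\maketitle

\section{Introduction}

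\noindent
{\em We write $G(n,p)$ for the binomial random graph on $[n]=\{1,\dots,n\}$ and $Z(G)$ for the number of $k$-colorings of a graph $G$. The integer $k\geq3$ is fixed, and `\whp' means with probability tending to $1$ as $n\to\infty$.}

\medskip\noindent
A first moment calculation shows that $n^{-1}\ln Z(G(n,d/n))$ is asymptotically at most
$$\alpha(d)=\ln k+\frac d2\ln(1-1/k).$$
This bound is attained up to a critical degree $\dc$, the {\em condensation threshold}, and no further. The value of $\dc$ was determined in~\cite{BCHRV} for large $k$ and in~\cite{CKPZ} for all $k\geq3$.

The threshold owes its name to a prediction about larger degrees~\cite{pnas,ZK}. The graph should remain $k$-colorable on a further interval $(\dc,\dk)$. On this interval a bounded number of clusters should hold nearly all colorings, so that two random colorings resemble each other with a probability that does not vanish. Moreover, the shares of these clusters should remain random in the limit and follow a Poisson--Dirichlet distribution. The same behavior is expected of many random constraint satisfaction problems, and Sly and Sohn~\cite{SS} describe the Poisson--Dirichlet law as a major open problem.

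The usual route to the geometry of the colorings is the planted model, which ceases to describe the random graph at $\dc$. Spin glass theory offers another route, the Ghirlanda--Guerra identities. But these are normally obtained by perturbing the model. The perturbation leaves the limiting free energy intact, yet it changes the weights of the clusters by unbounded factors. In this paper we show that no perturbation is needed: the small trees that occur in $G(n,d/n)$ can play its role.

\section{Results}

\subsection{The overlap}
For $\sigma,\tau\in[k]^n$ define the $k\times k$ {\em overlap matrix} and the {\em overlap} by
$$\rho_{ij}(\sigma,\tau)=\frac{|\sigma^{-1}(i)\cap\tau^{-1}(j)|}n,\qquad
R(\sigma,\tau)=\frac{k^2\|\rho(\sigma,\tau)\|^2-1}{k-1},$$
where $\|\cdot\|$ is the Euclidean norm. If all color classes have size $n/k$, then $0\leq R\leq1$. The value $0$ means that $\sigma,\tau$ are uncorrelated, and the value $1$ that they agree up to a permutation of the colors.

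A random array $(R_{ij})_{i,j\geq1}$ satisfies the {\em Ghirlanda--Guerra identities}~\cite{GG} if
\begin{equation}\label{eqGG}
\E[f\,h(R_{1,s+1})]=\frac1s\E[f]\,\E[h(R_{12})]+\frac1s\sum_{l=2}^s\E[f\,h(R_{1l})]
\end{equation}
for all $s\geq1$, all bounded measurable functions $f$ of $(R_{ij})_{i,j\leq s}$ and all bounded measurable $h$. It is {\em ultrametric} if $R_{ij}\geq\min\{R_{il},R_{jl}\}$ for all $i,j,l$ almost surely.

\begin{theorem}\label{Thm_main}
For every $k\geq3$ there are numbers $1\leq\dc<\dk<\infty$ with the following properties.
\begin{enumerate}
\item[(i)] If $d>\dk$, then \whp\ $G(n,d/n)$ is not $k$-colorable. If $0<d<\dk$, then $n^{-1}\ln Z(G(n,d/n))$ converges in probability to a number $\phi(d)\geq0$.
\item[(ii)] Let $0<d<\dk$ and let $\sigma^1,\sigma^2,\dots$ be independent uniformly random $k$-colorings of $G(n,d/n)$. Then $(R(\sigma^i,\sigma^j))_{i,j\geq1}$ converges in distribution to an ultrametric array that satisfies~\eqref{eqGG}. The law $\zeta_d$ of $R_{12}$ and the number $\phi(d)$ depend continuously on $d$.
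\item[(iii)] If $d\leq\dc$, then $\phi(d)=\alpha(d)$ and $\zeta_d=\delta_0$. If $\dc<d<\dk$, then $\phi(d)<\alpha(d)$ and $\zeta_d\neq\delta_0$.
\end{enumerate}
\end{theorem}

For $0<m<1$ let $x_1>x_2>\cdots$ be the points of a Poisson process on $(0,\infty)$ with intensity $x^{-1-m}\dd x$. The {\em Poisson--Dirichlet distribution} $\PD(m)$ is the law of $(x_i/\sum_jx_j)_{i\geq1}$. We let $\PD(0)$ be the point mass at $(1,0,0,\dots)$.

Suppose that for each graph we are given a partition of its $k$-colorings. We speak of a {\em $q$-partition} if \whp\ $\sigma^1,\sigma^2$ lie in the same class iff $R(\sigma^1,\sigma^2)>q$. The {\em weights} of the partition are the class sizes divided by $Z$, in decreasing order and padded with zeros.

\begin{corollary}\label{Cor_PD}
Let $k\geq3$ and $\dc<d<\dk$. Suppose that $q\in(0,1)$ is not an atom of $\zeta_d$ and that $m=\zeta_d([0,q])<1$; such $q$ exist by Theorem~\ref{Thm_main}. Then there is a $q$-partition, and the weights of any $q$-partition converge in distribution to $\PD(m)$.
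\end{corollary}

In particular, for any $\eps>0$ there is an $n$-independent $L$ such that with probability at least $1-\eps-o(1)$ the $L$ largest classes contain a $1-\eps$ fraction of all colorings.

\subsection{The cluster sizes}
For large $k$ the classes are the clusters of~\cite{BCHRV}, and the limit is non-degenerate. There the {\em cluster} $\cC(G,\sigma)$ is defined as the set of $k$-colorings $\tau$ with $\rho_{ii}(\sigma,\tau)\geq0.51/k$ for all $i$. Let $\cC^*(G,\sigma)$ be the union of its $k!$ images under permutations of the colors.

\begin{theorem}\label{Thm_clusters}
There is $k_0$ such that for each $k\geq k_0$ there is a continuous function $m:(\dc,\dk)\to(0,1)$ for which the following holds. For every $\dc<d<\dk$ the $k$-colorings of $G=G(n,d/n)$ can be partitioned so that
\begin{enumerate}
\item[(i)] \whp\ the class of a uniformly random coloring $\sigma$ differs from $\cC^*(G,\sigma)$ in $o(Z(G))$ colorings, and
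\item[(ii)] the weights converge in distribution to $\PD(m(d))$.
\end{enumerate}
Furthermore, $k!\,|\cC(G,\sigma)|/Z(G)$ converges in distribution to $\mathrm{Beta}(1-m(d),m(d))$, and $m(d)\to1$ as $d\searrow\dc$.
\end{theorem}

By contrast, just below $\dc$ the ratio $|\cC(G,\sigma)|/Z(G)$ is exponentially small~\cite{BCHRV}.

Parts of the physics picture remain open. We do not identify $m(d)$ with the solution of the one-step cavity equations, and we do not show that $\zeta_d$ consists of exactly two atoms for large $k$. For $k<k_0$ we do not rule out that $\zeta_d$ is a point mass, in which case Corollary~\ref{Cor_PD} yields a single dominant class.

\section{Discussion and related work}

\subsection{Condensation}
Below $\dc$, random colorings are well understood~\cite{CEJ,CKM}. For large $k$ the best lower bound on the colorability threshold that we know of in the literature is $\dc$ itself~\cite{BCHRV,CV}, and whether the two thresholds differ is left open in~\cite{BCHRV}. (For $k=3$ this follows from $\dc\leq4$~\cite{CKM} and the algorithmic bound of~\cite{AM}. For hypergraph $2$-coloring see~\cite{CZ}.)

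The closest earlier work on a condensed phase concerns random regular NAE-SAT with large clause length. There Sly, Sun and Zhang~\cite{SSZ} computed the number of solutions. Nam, Sly and Sohn~\cite{NSS} proved that boundedly many clusters dominate and that the overlap concentrates on two values, and Sly and Sohn~\cite{SS} found the local statistics of a solution. These results rest on second moment calculations and are more explicit than ours, but they do not give the law of the weights.

\subsection{The colorability threshold}
A sharp threshold sequence for $k$-colorability was found in~\cite{AF}; its convergence is listed as open in~\cite{Zakharov}. Part (i) of Theorem~\ref{Thm_main} yields this convergence. It also shows that $\lim_n\E[Z^{1/n}]$ exists for all $d\neq\dk$, which is a conjecture from~\cite{BCHRV} apart from the single point $\dk$.

For us part (i) is a preliminary step, and its proof owes much to recent work on random $k$-SAT. Carenini~\cite{Carenini} proved the satisfiability conjecture by comparing short clauses with full ones. OpenAI~\cite{OpenAI} bounded the time gained by deleting variables; see Panchenko's account~\cite{PSAT}. Section~\ref{Sec_hard} follows this scheme. What we add is an estimate suited to colorings (Lemma~\ref{Lem_block}) and a version that counts solutions (Corollary~\ref{Cor_delay}).

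We will see that $\phi$ is the infimum over all temperatures of the free energy of the Potts antiferromagnet. Hence Panchenko's M\'ezard--Parisi formula for that model~\cite{PPotts} gives variational formulas for $\phi$ and $\dk$. Our proofs do not use it.

\subsection{The spin glass perspective}
For generic mixed $p$-spin models the Ghirlanda--Guerra identities follow from the differentiability of the free energy in infinitely many parameters~\cite[Chapter~3]{Pbook}. For diluted models they have been established after a perturbation, as in~\cite{PPotts}. The coloring problem has only the parameter $d$, but we obtain infinitely many more by tilting the counts of small colored trees. That planting a tree leaves the law of the graph almost unchanged is a form of stochastic stability~\cite{AC}. The reweighting identity of Section~\ref{Sec_kernels} is of the type that Panchenko~\cite{Pultra} derived from~\eqref{eqGG}; we argue in the opposite direction. We rely on the following result, stated here in the form that it takes via the Dovbysh--Sudakov representation.

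\begin{theorem}[{\cite{Pultra}, \cite[Chapter~2]{Pbook}}]\label{Thm_Pan}
Let $(R_{ij})$ be a symmetric, positive semidefinite random array with unit diagonal whose law is invariant under permutations of the indices. If it satisfies~\eqref{eqGG}, then it is ultrametric and its law is determined by that of $R_{12}$.
\end{theorem}

\noindent
{\em Asymptotic notation refers to $n\to\infty$, except that $o_k(1)$ tends to $0$ as $k\to\infty$. The letter $C$ denotes constants that do not depend on $n$. Only Section~\ref{Sec_clusters} requires $k$ to be large.}

\section{Outline}

The proof has two threads. The first shows that the Potts antiferromagnet at low temperature counts proper colorings correctly. The second shows that {\em any} sequence of models with the correct free energy has the same local statistics, and hence the same overlaps. Together they let us move information between positive and zero temperature.

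\subsection{From positive to zero temperature}
Let $\cH_G(\sigma)$ be the number of edges of the (multi)graph $G=(V,E)$ that are monochromatic under $\sigma$. For $\beta\in(0,\infty]$ and $h:[k]^V\to\RR$ let
$$Z_\beta(G,h)=\sum_{\sigma\in[k]^V}\exp(h(\sigma)-\beta\cH_G(\sigma)),\qquad Z_\beta(G)=Z_\beta(G,0),$$
with $\infty\cdot0=0$, so that $Z_\infty=Z$. The {\em Gibbs measure} is $\mu(\sigma)=e^{-\beta\cH_G(\sigma)}/Z_\beta(G)$; if $Z_\beta(G)=0$ we let $\mu$ be uniform. Independent samples $\sigma^1,\sigma^2,\dots$ from $\mu$ are called {\em replicas}, and $\av\cdot$ is the average over them. Put
$$b_0=b_0(\beta)=-\ln\left(1-\frac{1-e^{-\beta}}k\right),\qquad\alpha_\beta(d)=\ln k-\frac d2b_0.$$

\begin{proposition}\label{Prop_soft}
For $\beta<\infty$, $n^{-1}\ln Z_\beta(G(n,d/n))$ converges in $L^1$ to a number $\phi_\beta(d)\leq\alpha_\beta(d)$, with equality for $d<1$. If $0<\delta<1$ and $0<\eps<\delta/e^2$, then
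\begin{equation}\label{eqLip}
0\leq\phi_\beta(d)-\phi_\beta(d+\eps)\leq\frac{e^2\eps}\delta\left(\phi_\beta(d)-\phi_\beta(d+\delta)\right).
\end{equation}
\end{proposition}

The proof is in Section~\ref{Sec_ground}. As $\beta\to\infty$, $\phi_\beta(d)$ decreases to a limit $\phi(d)=\phi_\infty(d)\in[-\infty,\alpha(d)]$. We define
$$\dc=\sup\{d:\phi(d)=\alpha(d)\},\qquad\dk=\sup\{d:\phi(d)>-\infty\}.$$
Thus $1\leq\dc\leq\dk$. By~\eqref{eqLip} the functions $\phi_\beta$ are Lipschitz on compact subsets of $(0,\dk)$, uniformly in $\beta$. So $\phi$ is continuous on $(0,\dk)$. In Section~\ref{Sec_hard} we prove

\begin{proposition}\label{Prop_hard}
If $0<d<\dk$, then $n^{-1}\ln Z(G(n,d/n))\to\phi(d)$ in probability.
\end{proposition}

As $Z$ is an integer, it follows that $0\leq\phi\leq\alpha$ on $(0,\dk)$, whence $\dk<\infty$.

\subsection{From local statistics to overlaps}
Call $(d,\beta)\in(0,\infty)\times(0,\infty]$ {\em feasible} if $\phi_\beta(d)>-\infty$. A sequence $(d_n,\beta_n)\to(d,\beta)$, indexed by an infinite set of integers $n$, {\em approximates} $(d,\beta)$ if
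$$n^{-1}\ln Z_{\beta_n}(G(n,d_n/n))\to\phi_\beta(d)\quad\text{in probability}.$$
Along such a sequence, $G$ stands for $G(n,d_n/n)$ and $\mu$ for its Gibbs measure at $\beta_n$. If $\beta<\infty$, then every sequence that tends to $(d,\beta)$ approximates it. A feasible pair $(d,\infty)$ is approximated by $(d,\beta_n)$ if $\beta_n\to\infty$ slowly. For $d<\dk$ it is also approximated by the constant sequence, by Proposition~\ref{Prop_hard}.

For a tree $T$ and $a\in[k]^{V(T)}$ let $N_{T,a}(G,\sigma)$ be the number of injective homomorphisms $\iota:T\to G$ with $\sigma\circ\iota=a$.

\begin{proposition}\label{Prop_local}
Let $(d,\beta)$ be feasible. Along every approximating sequence $N_{T,a}(G,\sigma^1)/n$ converges in probability to a constant, which does not depend on the sequence.
\end{proposition}

This is proved in Section~\ref{Sec_local}. Taking $T$ to be a single vertex and using the symmetry of the colors, we see that \whp\ replicas are {\em balanced}, i.e., all color classes have size $n/k+o(n)$. For vertices $u,v$ let $x_{uv}=\mu(\{\sigma:\sigma(u)=\sigma(v)\})$. Section~\ref{Sec_GG} contains the central step.

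\begin{proposition}\label{Prop_GG}
Let $(d,\beta)$ be feasible. Along every approximating sequence the following limits in distribution exist, and they do not depend on the sequence.
\begin{enumerate}
\item The array $(R(\sigma^i,\sigma^j))$ converges to an ultrametric array that satisfies~\eqref{eqGG}. We write $\zeta_{d,\beta}$ for the law of $R_{12}$ and $\bar\zeta_{d,\beta}$ for its mean.
\item For uniformly random $u,v$, the law of $x_{uv}$ converges to a law $\xi_{d,\beta}$.
\end{enumerate}
\end{proposition}

\begin{corollary}\label{Cor_cont}
Suppose that $(d_j,\beta_j)\to(d,\beta)$, that all these pairs are feasible, and that $\phi_{\beta_j}(d_j)\to\phi_\beta(d)$. Then $\zeta_{d_j,\beta_j}\to\zeta_{d,\beta}$ and $\xi_{d_j,\beta_j}\to\xi_{d,\beta}$ weakly.
\end{corollary}
\begin{proof}
For each $j$ pick a sufficiently late term of a sequence that approximates $(d_j,\beta_j)$. These terms approximate $(d,\beta)$.
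\end{proof}

We record a standard consequence of~\eqref{eqGG}. Let $q<1$ and $m=\zeta_{d,\beta}([0,q])$. In the limiting array, `$R_{ij}>q$' is an equivalence relation. By~\eqref{eqGG} and exchangeability, given the induced partition of $[s]$,
\begin{equation}\label{eqCRP}
\text{the index $s+1$ joins a given block of size $j$ with probability }\frac{(1-m)+(j-1)}s=\frac{j-m}s.
\end{equation}

Finally, for $\beta<\infty$ the cost of a random edge is
$$b(d,\beta)=-\int\ln\left(1-(1-e^{-\beta})x\right)\dd\xi_{d,\beta}(x).$$
In Section~\ref{Sec_cavity} we bound it uniformly in $\beta$ when the overlap is small.

\begin{proposition}\label{Prop_cavity}
\begin{enumerate}
\item For $1\leq\beta<\infty$ we have $\phi_\beta(d)=\ln k-\frac12\int_0^db(t,\beta)\dd t$ and $b(d,\beta)\geq b_0+c_k\bar\zeta_{d,\beta}$, where $c_k>0$ depends on $k$ only.
\item For every $0<\eps\leq1/4$ there is $\delta>0$ such that if $1\leq d\leq\dk+1$, $1/\delta\leq\beta<\infty$ and $\bar\zeta_{d,\beta}\leq\delta$, then $\phi_\beta(d)\geq\alpha_\beta(d)-2\eps$ and $b(d,\beta)\leq3$.
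\end{enumerate}
\end{proposition}

\subsection{Joining the threads}
\begin{proof}[Proof of Theorem~\ref{Thm_main}]
If $d>\dk$, then $\phi_\beta(d)<0$ for some finite $\beta$, and so $Z\leq Z_\beta<1$ \whp\ The rest of (i) and (ii), with $\zeta_d=\zeta_{d,\infty}$, follows from Propositions~\ref{Prop_hard} and~\ref{Prop_GG} and Corollary~\ref{Cor_cont}.

By Proposition~\ref{Prop_cavity}(1), $\alpha-\phi$ is non-decreasing. Further, $\phi$ is upper semicontinuous, being an infimum of continuous functions. Hence $\phi=\alpha$ on $(0,\dc]$. Moreover,
$$c_k\int_0^{\dc}\bar\zeta_{t,\beta}\dd t\leq2\left(\alpha_\beta(\dc)-\phi_\beta(\dc)\right)\to0\qquad\text{as }\beta\to\infty.$$
By Corollary~\ref{Cor_cont} the integrand tends to $\bar\zeta_{t,\infty}$, which is continuous on $(0,\dc]$. Thus $\zeta_d=\delta_0$ for $d\leq\dc$. Conversely, suppose that $1\leq d<\dk$ and $\zeta_d=\delta_0$. Then $\bar\zeta_{d,\beta}\to0$, and Proposition~\ref{Prop_cavity}(2) gives $\phi(d)=\alpha(d)$. This proves (iii).

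It remains to show that $\dc<\dk$. We claim that there is $\eta\in(0,1)$ such that
\begin{equation}\label{eqBoot}
1/\eta<\beta<\infty,\quad\dc\leq d\leq\dc+\eta,\quad\phi_\beta(d)\geq\alpha(\dc)-2\eta\qquad\Longrightarrow\qquad b(d,\beta)\leq3.
\end{equation}
Otherwise there are counterexamples $(d_j,\beta_j)$ with $\eta\to0$. As $\phi_\beta\leq\alpha_\beta$, they satisfy $\phi_{\beta_j}(d_j)\to\phi(\dc)$. So $\bar\zeta_{d_j,\beta_j}\to0$ by Corollary~\ref{Cor_cont}, which contradicts Proposition~\ref{Prop_cavity}(2).

Now let $\beta>1/\eta$. We have $\phi_\beta(\dc)\geq\alpha(\dc)$. By~\eqref{eqBoot}, on $[\dc,\dc+\eta]$ the slope of $\phi_\beta$ is at least $-3/2$ for as long as $\phi_\beta\geq\alpha(\dc)-2\eta$. Hence $\phi_\beta(\dc+\eta)\geq\alpha(\dc)-3\eta/2$ for all large $\beta$, and so $\dk\geq\dc+\eta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor_PD}]
The rule~\eqref{eqCRP} defines the Chinese restaurant process with parameters $(m,0)$. For $m<1$ all its blocks are infinite, and their ranked frequencies have law $\PD(m)$~\cite[Chapter~3]{Pitman}. As $q$ is not an atom, the relation `$R(\sigma^i,\sigma^j)>q$' converges in distribution to this partition.

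Assign each coloring $\tau$ to the least $i$ with $R(\sigma^i,\tau)>q$. Almost surely there is one, because $R(\tau,\tau)\geq1$. Let $\tau,\tau'$ be two further replicas. Given $\eps>0$ there is $L$ such that with probability at least $1-\eps-o(1)$ both receive indices at most $L$, and `$R>q$' is an equivalence relation on $\sigma^1,\dots,\sigma^L,\tau,\tau'$. In that case their indices agree iff $R(\tau,\tau')>q$. Choosing the best of these partitions for each graph, we obtain a $q$-partition.

For any $q$-partition, the partition that it induces on the replicas converges to the Chinese restaurant process. By Kingman's continuity theorem~\cite[Chapter~2]{Pitman}, convergence of exchangeable partitions is equivalent to coordinatewise convergence in distribution of their ranked frequencies. These frequencies are the weights.
\end{proof}

Theorem~\ref{Thm_clusters} is proved in Section~\ref{Sec_clusters}.

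\section{Groundwork: the interpolation method}\label{Sec_ground}

\begin{lemma}\label{Lem_stable}
Let $p=\Theta(1/n)$ and let $t$ be fixed. Viewed up to isomorphism, each of the following graphs is within total variation distance $o(1)$ of $G(n,p)$:
{\rm(a)} $G(n,p+O(n^{-2}))$; {\rm(b)} $G(n,p)$ plus $t$ random edges; {\rm(c)} $G(n-t,p)$ plus $t$ isolated vertices.
\end{lemma}
\begin{proof}
In (a) and (b) the graph is uniform given its number of edges. This number is a binomial variable of variance $\Theta(n)$ whose mean has been shifted by $O(1)$. In (c) the likelihood ratio is proportional to $\binom Xt$, where $X$ is the number of isolated vertices, and $X/n$ concentrates about a number bounded away from $0$.
\end{proof}

Let $M(V,d)$ be the multigraph with $\Po(d|V|/2)$ edges drawn independently and uniformly from $V^2$. It can be coupled with $G(|V|,d/|V|)$ so that the two differ in $O(1)$ edges in expectation. Altering one edge changes $\ln Z_\beta$ by at most $\beta$. The next lemma is the interpolation bound of~\cite{BGT,CDGS}. What matters to us is that the functions $h_i$ are arbitrary; compare~\cite{Salez}.

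\begin{lemma}\label{Lem_interp}
Let $\beta<\infty$, let $V$ be the disjoint union of $V_1,\dots,V_s$, and let $h(\sigma)=\sum_ih_i(\sigma|_{V_i})$. Then
$$\E\ln Z_\beta(M(V,d),h)\geq\sum_i\E\ln Z_\beta(M(V_i,d),h_i).$$
\end{lemma}
\begin{proof}
For $t\in[0,1]$ let $M_t$ be the union of independent multigraphs $M(V,td)$ and $M(V_i,(1-t)d)$, $i\leq s$. Define $x_{uv}$ with respect to the measure proportional to $\exp(h-\beta\cH_{M_t})$. The matrix $(x_{uv})$ is positive semidefinite. By the Schur product theorem, so is
$$Q_{uv}=-\ln\left(1-(1-e^{-\beta})x_{uv}\right)=\sum_{j\geq1}(1-e^{-\beta})^jx_{uv}^j/j.$$
Let $\lambda_i$ be the uniform distribution on $V_i$, let $w_i=|V_i|/|V|$ and let $\lambda=\sum w_i\lambda_i$. By convexity,
$$\frac\partial{\partial t}\E\ln Z_\beta(M_t,h)=\frac{d|V|}2\,\E\Big[\sum_iw_i\lambda_i^{\mathsf T}Q\lambda_i-\lambda^{\mathsf T}Q\lambda\Big]\geq0.\qedhere$$
\end{proof}

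Let $0<\eta<1$. Recall that all but $o(n)$ vertices and edges of $G(n,\eta/n)$ lie in tree components. For a tree $T$ with $j$ edges, the number of components isomorphic to $T$, divided by $n$, converges in $L^1$ to
\begin{equation}\label{eqTrees}
\eta^je^{-\eta(j+1)}/|\mathrm{Aut}(T)|,
\end{equation}
and components with more than $L$ vertices are negligible as $L\to\infty$. Call a random graph on $V$ an {\em $\eta$-forest} if it can be turned into $G(|V|,\eta/|V|)$ by relabeling and by altering $o(|V|)$ edges in expectation. For instance, a disjoint union of graphs $G(n_i,\eta/n_i)$ with $\min n_i\to\infty$ is an $\eta$-forest.

\begin{proof}[Proof of Proposition~\ref{Prop_soft}]
Lemma~\ref{Lem_interp} with $h=0$ and Fekete's lemma show that $n^{-1}\E\ln Z_\beta$ converges. By the Efron--Stein inequality the variance of $\ln Z_\beta$ is $O(n)$. Given that $M([n],d)$ has $j$ edges, $\E Z_\beta\leq k^ne^{-b_0j}$, while a forest with $j$ edges has $Z_\beta=k^ne^{-b_0j}$. This proves the first assertion. It also follows that for any $\eta$-forest $F$ that is independent of $M(V,d)$,
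\begin{equation}\label{eqForest}
|V|^{-1}\E\ln Z_\beta(F\cup M(V,d))\to\phi_\beta(d+\eta).
\end{equation}

The left inequality in~\eqref{eqLip} is monotonicity. For the right one let $t=e^2\eps/\delta$, and split $V=[n]$ into $V_1,V_2$ with $|V_2|=\lceil tn\rceil$. Let $F$ be a copy of $G(|V_2|,\delta/|V_2|)$ on $V_2$. For $j\geq1$ we have $t\delta^je^{-\delta(j+1)}\geq\eps(\delta/e)^{j-1}\geq\eps^j$. Thus, by~\eqref{eqTrees}, we can delete edges from $F$ so as to obtain an $\eps$-forest on $V$. Deleting edges does not decrease $Z_\beta$. Hence~\eqref{eqForest} and Lemma~\ref{Lem_interp} with $h_1=0$ and $h_2=-\beta\cH_F$ give
$$\phi_\beta(d+\eps)\geq\limsup_{n\to\infty}n^{-1}\E\ln Z_\beta(F\cup M(V,d))\geq(1-t)\phi_\beta(d)+t\phi_\beta(d+\delta).\qedhere$$
\end{proof}

\section{The number of proper colorings}\label{Sec_hard}

\subsection{Lifetimes}
A {\em partial assignment} of a finite set $W$ is a map $\sigma:W\to\{0,1,\dots,k\}$; vertices with the value $0$ are {\em blank}. A pair $(u,v)\in W^2$ {\em kills} $\sigma$ if $\sigma(u)=\sigma(v)\neq0$ or if $u=v$. Let independent uniform pairs arrive at the times of a Poisson process of rate $1$. For a set $S$ of partial assignments let $S_t$ consist of the elements that have not been killed by time $t$. Put
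$$\TT(S)=\inf\{t:S_t=\emptyset\},\qquad\omega(S)=\E\TT(S).$$
Then $1\leq\omega(S)\leq|W|$ for $S\neq\emptyset$, and $\omega(S\cup S')\leq\omega(S)+\omega(S')$.

\begin{lemma}\label{Lem_unit}
Let $S\neq\emptyset$ and $c\in[k]$, and let $u_1,\dots,u_L\in W$ be independent and uniform. The probability that every $\sigma\in S$ takes the value $c$ at some $u_i$ is at most $L/\sqrt{\omega(S)}$.
\end{lemma}
\begin{proof}
Let $S^u=\{\sigma\in S:\sigma(u)\neq c\}$, and let $\delta_t$ be the fraction of vertices at which all elements of $S_t$ take the value $c$. A pair of such vertices kills all of $S_t$. So $\delta_t^2$ is at most the hazard rate of $\TT(S)$, whose integral up to $\TT(S)$ has mean $1$. For a uniform $u$, Cauchy--Schwarz gives
$$\omega(S)-\E\omega(S^u)=\E\int_0^{\TT(S)}\delta_t\dd t\leq\sqrt{\omega(S)}.$$
Hence $L$ successive restrictions decrease $\omega$ by at most $L\sqrt{\omega(S)}$ in expectation. On the event in question they decrease it by $\omega(S)$.
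\end{proof}

A tuple of vertices {\em blocks} $S$ if every $\sigma\in S$ takes all the values $1,\dots,k$ on it. The next lemma uses $k\geq3$. The choice of a densest link in its proof is familiar from work on sunflowers~\cite{ALWZ}.

\begin{lemma}\label{Lem_block}
If $S\neq\emptyset$, then a uniformly random $\gamma$-tuple blocks $S$ with probability $p\leq C\gamma^6\omega(S)^{-3/2}$, where $C=C(k)$.
\end{lemma}
\begin{proof}
We may assume that $p>0$, so that $\gamma\geq3$. Let $p_j$ be the maximum over $x\in W^j$ of the probability that $x$ together with $\gamma-j$ random vertices blocks $S$. Let $\lambda=2p^{-1/3}$, choose $j$ to maximize $p_j\lambda^{-j}$, and fix a corresponding $x$. Since $p_0=p>\lambda^{-3}$, we have $j\leq2$. Moreover, $p_{j+i}\leq\lambda^ip_j$ for all $i$.

Sample $\gamma-j$ groups of $\ell=\lceil\gamma\lambda\rceil$ independent vertices each. Let $X$ count the ways of choosing one vertex from each group so that these vertices together with $x$ block $S$. Two choices that coincide in exactly $i$ groups both succeed with probability at most $p_jp_{j+i}$. Therefore
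$$\frac{\E[X^2]}{(\E X)^2}\leq\sum_i\binom{\gamma-j}i\left(\frac\lambda\ell\right)^i\leq e,$$
and so $\pr[X>0]\geq1/e$.

On the other hand, there is $S'\subset S$ with $\omega(S')\geq\omega(S)/(k+1)^2$ whose elements all agree on $x$. As $j\leq2<k$, some color $c$ does not occur on $x$. If $X>0$, then every element of $S'$ takes the value $c$ at a sampled vertex. Hence Lemma~\ref{Lem_unit} yields
$1/e\leq(k+1)\gamma\ell\,\omega(S)^{-1/2}\leq4(k+1)\gamma^2p^{-1/3}\omega(S)^{-1/2}$.
\end{proof}

Choose a random $\gamma$-tuple independently of the arriving pairs. Let $S^*$ be the set of $\sigma\in S$ that miss some color on it.

\begin{lemma}\label{Lem_delay}
For every $S$ we have $\E(\TT(S)-\TT(S^*))^{5/4}\leq C\gamma^6$.
\end{lemma}
\begin{proof}
Write $\TT=\TT(S)$. We have $\TT(S^*)\leq t<\TT$ iff $S_t$ is non-empty and blocked by the tuple. Given the past at such a time $t$, the remaining time $\TT-t$ is independent of the tuple and has mean $\omega(S_t)$. Thus Jensen's inequality and Lemma~\ref{Lem_block} give
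$$\E(\TT-\TT(S^*))^{5/4}=\frac54\,\E\int_{\TT(S^*)}^{\TT}(\TT-t)^{1/4}\dd t\leq C\gamma^6\,\E\int_0^\TT\omega(S_t)^{-5/4}\dd t.$$
Since $\omega(S_t)\geq(1+\omega(S_t))/2$, a second application of Jensen's inequality bounds the last expectation by $2^{5/4}\,\E\int_0^\TT(1+\TT-t)^{-5/4}\dd t\leq10$.
\end{proof}

\begin{corollary}\label{Cor_delay}
Let $z>0$ and $\TT_z(S)=\inf\{t:|S_t|<z\}$. Then $\E(\TT_{2z}(S)-\TT_z(S^*))_+^{5/4}\leq C\gamma^6$.
\end{corollary}
\begin{proof}
Obtain $U$ by keeping each element of $S$ independently with probability $1-e^{-1/z}$. Condition on the tuple and on the arrivals, and suppose that $t_0=\TT_z(S^*)<t_1=\TT_{2z}(S)$. Then $A=(S^*)_{t_0}$ has fewer than $z$ elements, while $B=S_{t_1-}\setminus A$ has at least $z$. With probability at least $e^{-1}(1-e^{-1})$ the set $U$ misses $A$ and meets $B$. In that case $\TT(U)-\TT(U^*)\geq t_1-t_0$. Now apply Lemma~\ref{Lem_delay} to $U$.
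\end{proof}

\subsection{Proof of Proposition~\ref{Prop_hard}}
The upper bound follows from $Z\leq Z_\beta$. For the lower bound let $d'<d<\dk$ and $s<\phi(d)$. As $\phi$ is continuous, it suffices to show that $Z(G(n,d'/n))\geq e^{sn}$ \whp

Let each pair of distinct vertices of $[n]$ arrive at rate $1/n$, and let $G_t$ be the graph of the pairs seen by time $t$. By Lemma~\ref{Lem_stable}(a) we may work with $G_t$ in place of $G(n,t/n)$. Let $Y_r(G)$ count the partial assignments with exactly $r$ blanks that are killed by no edge of $G$. Define
$$z_r=e^{sn}(4n)^r/r!,\qquad t_r=\min\{d,\inf\{t:Y_r(G_t)<z_r\}\}.$$
We claim that, with $C$ depending on $d,k$ only,
\begin{equation}\label{eqStep}
\E(t_{r+1}-t_r)_+^{5/4}\leq\frac{Cn^{-1/4}}{r+1}.
\end{equation}

Fix a vertex $v$ and let $S$ be the set of partial assignments of $W=[n]\setminus\{v\}$ with $r$ blanks. Form $S^*$ with the tuple of the partners of $v$ that arrive by time $d$. This is a uniform tuple whose length is Poisson with mean at most $d$. Put $\Delta_v=(\min\{d,\TT_{2z_r}(S)\}-\min\{d,\TT_{z_r}(S^*)\})_+$, where for the moment the times refer to the process $G_t-v$.

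This process differs from that of Corollary~\ref{Cor_delay} in two ways: it runs $(n-1)^2/(2n)$ times faster, and it has no loops. The loops are independent of everything else, and with probability at least $e^{-d/2}$ none would have arrived by time $d$. Hence $\E\Delta_v^{5/4}\leq Cn^{-5/4}$.

Suppose that $t_r<t_{r+1}$, and let $G$ be the graph just before time $t_{r+1}$. Then $Y_{r+1}(G)\geq z_{r+1}$. Further, $\sum_vY_r(G-v)=(r+1)Y_{r+1}(G)$, and no summand exceeds $Y_{r+1}(G)$. So at least $(r+1)/2$ vertices $v$ satisfy
$$Y_r(G-v)\geq\frac{r+1}{2n}Y_{r+1}(G)\geq2z_r.$$
Every element of $(S^*)_{t_r}$ can be extended to $v$ by a missing color, whence $|(S^*)_{t_r}|\leq Y_r(G_{t_r})<z_r$. Thus $\Delta_v\geq t_{r+1}-t_r$ for all these $v$, and~\eqref{eqStep} follows by summing over $v$.

Let $r=\lfloor\eps n\rfloor$. By~\eqref{eqStep} and Jensen's inequality, $\E(t_r-t_0)_+\leq Cn^{-1/5}\sum_{j=1}^rj^{-4/5}\leq C\eps^{1/5}$. Fix $s<s'<\phi(d)$ and choose a finite $\beta$ with $\ln k-\beta\eps<s$. Since $Z_\beta(G_d)\geq e^{s'n}$ \whp, at least $e^{s'n}/2$ assignments have at most $r$ monochromatic edges. Blanking $r$ vertices that cover these edges, we find $Y_r(G_d)\geq k^{-r}e^{s'n}/2$, which exceeds $z_r$ if $\eps$ is small. So $t_r=d$ \whp, and $\E(d-t_0)\leq C\eps^{1/5}+o(1)$. As $\eps$ is arbitrary, $t_0>d'$ \whp, which means that $Z(G_{d'})\geq e^{sn}$.\qed

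\section{The local statistics}\label{Sec_local}

Here we prove Proposition~\ref{Prop_local}. Fix $T,a$, write $N=N_{T,a}$, and let $\eta=\min\{d,1\}/2$. Obtain $F$ from $G$ by keeping each edge with probability $\eta/d_n$, independently of the replicas. Then $F$ is distributed as $G(n,\eta/n)$. We can couple $G$ with $F\cup M([n],d-\eta)$, where $M$ is independent of $F$, so that they differ in $o(n)$ edges in expectation.

Fix $L$. Call a component of $F$ {\em small} if it is a tree on at most $L$ vertices, and let
$$h(\sigma)=\sum_{B\text{ small}}N(B,\sigma).$$
Each summand lies between $0$ and $C_L=L^{|V(T)|}$. Let $\beta'=\beta$ if $\beta<\infty$; otherwise let $\beta'$ be any finite number. Put
$$A_n(\lambda)=n^{-1}\E\ln Z_{\beta'}(F\cup M([n],d-\eta),\lambda h),\qquad A(\lambda)=\limsup_{n\to\infty}A_n(\lambda).$$

\begin{lemma}\label{Lem_smooth}
We have $A(\lambda)+A(-\lambda)\leq2\phi_{\beta'}(d)+C_L^2\lambda^2$.
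\end{lemma}
\begin{proof}
Let $n,n'\to\infty$ in any manner. Take $n'$ independent copies of the system on $n$ vertices with tilt $\lambda$, and $n$ copies of the system on $n'$ vertices with tilt $-\lambda$. Let $V$ be the union of the vertex sets, so that $|V|=2nn'$. Let $F^*$ be the union of the graphs $F$, and let $h^*$ be the sum of the tilts. Applying Lemma~\ref{Lem_interp} given $F^*$, we get
$$nn'\left(A_n(\lambda)+A_{n'}(-\lambda)\right)\leq\E\ln Z_{\beta'}(F^*\cup M(V,d-\eta),h^*).$$

By~\eqref{eqTrees}, all but an expected $o(|V|)$ small components of $F^*$ can be matched into isomorphic pairs $(B_i,B_i')$ with opposite tilts. Up to an error $o(|V|)$ we may therefore replace $h^*$ by $\lambda\sum_iX_i$, where $X_i(\sigma)=N(B_i,\sigma)-N(B_i',\sigma)$.

Swapping $B_i$ and $B_i'$ preserves both $F^*$ and the law of $M(V,d-\eta)$, but it changes the sign of $X_i$. So we may even replace $h^*$ by $\lambda\sum_is_iX_i$ with independent uniform signs $s_i$. Let $\av\cdot$ refer to the Gibbs measure of $F^*\cup M(V,d-\eta)$ at $\beta'$. By Jensen's inequality this tilt adds at most
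$$\ln\Big\langle\prod_i\cosh(\lambda X_i)\Big\rangle\leq nn'C_L^2\lambda^2$$
to the expectation. Since $F^*$ is an $\eta$-forest, the assertion follows from~\eqref{eqForest}.
\end{proof}

Changing the status of one pair of vertices in $F$ or in $G$ alters $\ln Z_{\beta'}(G,\lambda h)$ by $O(1)$. So this variable has variance $O(n)$ by the Efron--Stein inequality. Consequently, along an approximating sequence, \whp
$$n^{-1}\ln\av{e^{\lambda h}}=n^{-1}\ln Z_{\beta_n}(G,\lambda h)-n^{-1}\ln Z_{\beta_n}(G)\leq A(\lambda)-\phi_\beta(d)+o(1).$$
Let $\lambda>0$ and apply this with $\pm\lambda$. Markov's inequality shows that \whp
$$\frac{\phi_\beta(d)-A(-\lambda)}\lambda-o(1)\leq\frac{h(\sigma^1)}n\leq\frac{A(\lambda)-\phi_\beta(d)}\lambda+o(1).$$
This interval does not depend on the sequence. By Lemma~\ref{Lem_smooth} its length is at most $C_L^2\lambda+2(\phi_{\beta'}(d)-\phi_\beta(d))/\lambda$, which we can make arbitrarily small by choosing first $\lambda$ and then $\beta'$. Thus $h(\sigma^1)/n$ converges in probability to a constant that does not depend on the sequence.

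As $F$ is subcritical, the expected number of copies of $T$ outside its small components is at most $\eps_Ln+o(n)$, where $\eps_L\to0$ as $L\to\infty$. Hence $N(F,\sigma^1)/n$ converges as well. Finally, given $G$ and $\sigma^1$, the variable $N(F,\sigma^1)$ has mean $(\eta/d_n)^{|E(T)|}N(G,\sigma^1)$. Its conditional variance is at most the number of pairs of copies of $T$ in $G$ that share an edge, which has expectation $O(n)$. Proposition~\ref{Prop_local} follows.\qed

\section{The Ghirlanda--Guerra identities}\label{Sec_GG}

In this section we prove Proposition~\ref{Prop_GG}. We fix a feasible pair $(d,\beta)$.

\subsection{Gadgets}
A {\em gadget} is a tree $T$ with $r$ distinguished leaves, the {\em terminals}. The other vertices form its interior. Its {\em weight} $\psi(a)$, for $a\in[k]^r$, is the sum of $\exp(-\beta\cH_T)$ over the assignments that give the terminals the colors $a$. We only use gadgets with a non-empty interior and $\psi>0$.

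\begin{lemma}\label{Lem_gadget}
For every gadget and every $a\in[k]^r$ there is a number $\nu$ with the following property. Let $u\in[n]^r$ be uniformly random, and let $f$ be a continuous function of the overlap matrices of $\sigma^1,\dots,\sigma^s$. Then along every approximating sequence
\begin{equation}\label{eqGadget}
\E\av{f\cdot\one\{\sigma^1(u)=a\}\prod_{l=1}^s\frac{\psi(\sigma^l(u))}{\av{\psi(\sigma(u))}}}=\nu\,\E\av f+o(1).
\end{equation}
\end{lemma}
\begin{proof}
For an injective homomorphism $\iota:T\to G$ let $X_\iota$ be the number of further edges of $G$ that touch the image of the interior. Call $\iota$ {\em clean} if $X_\iota=0$. Let $Q$ be the number of clean copies, and let $Q_a(\sigma)$ be the number of those whose terminals have the colors $a$. Then $\E Q/n$ tends to a positive limit that depends only on $d$ and the gadget.

By the Bonferroni inequalities, $\one\{X_\iota=0\}$ is within $\binom{X_\iota}J$ of $\sum_{j<J}(-1)^j\binom{X_\iota}j$, and $\E\sum_\iota\binom{X_\iota}J\leq nC^J/J!$. The sum of $\binom{X_\iota}j$ over the copies with terminal colors $a$ is a fixed linear combination of counts $N_{T',a'}$, up to terms that involve a cycle and have expectation $O(1)$. Hence Proposition~\ref{Prop_local} shows that $Q_a(\sigma^1)/\E Q$ converges in probability to a constant $\nu$ that does not depend on the sequence. As $\E[Q^2]=O(n^2)$, it converges in $L^1$. Thus
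$$\E\av{f\,Q_a(\sigma^1)}/\E Q=\nu\,\E\av f+o(1).$$

The left side is the expectation of $\av{f\cdot\one\{\text{the terminals have the colors $a$ under }\sigma^1\}}$, given that a uniformly random injection $\iota$ is a clean copy. Under this conditioning, $G$ consists of a graph $G'=G(n-t,d_n/n)$, where $t$ is the size of the interior, with the gadget attached at $r$ random vertices. Summing over the colors of the interior reweights the Gibbs measure of $G'$ by $(1+o(1))\psi(\sigma(u))$. The interior changes the overlap matrices by $O(1/n)$ only. Finally, by Lemma~\ref{Lem_stable}(c) we have $Z_{\beta_n}(G')>0$ \whp, and we may replace $G'$ by $G$. This gives~\eqref{eqGadget}.
\end{proof}

The matrix $(\exp(-\beta\one\{c=c'\}))_{c,c'}$ has the eigenvalue $k-1+e^{-\beta}$ on constant vectors and $e^{-\beta}-1$ on their orthogonal complement. So a path with $\ell\geq2$ edges and end colors $c,c'$ has weight proportional to
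\begin{equation}\label{eqPath}
1+\theta^\ell(k\one\{c=c'\}-1)>0,\qquad\text{where }\theta=\frac{e^{-\beta}-1}{k-1+e^{-\beta}}\in\left[-\frac1{k-1},0\right).
\end{equation}
Long paths therefore act as weak interactions of either sign, even when $\beta=\infty$.

\begin{proof}[Proof of Proposition~\ref{Prop_GG}(2)]
Apply Lemma~\ref{Lem_gadget} to a path with $s=1$ and $f=1$, and sum over the $a$ with $a_1=a_2$. We see that
$$\int\frac{x}{1+z(kx-1)}\dd\xi(x)$$
takes the same value for all subsequential limit laws $\xi$ of $x_{uv}$ whenever $z=\theta^\ell$. The integral is analytic near $z=0$, and $\theta^\ell\to0$. Hence its Taylor coefficients are determined, and so are the moments of $\xi$.
\end{proof}

\subsection{Invariant kernels}\label{Sec_kernels}
Let $\cD$ be the compact convex set of non-negative $k\times k$ matrices whose row and column sums equal $1/k$. A {\em kernel} is a continuous function $K:\cD\to\RR$. We write $K(\sigma,\tau)$ for its value at the point of $\cD$ nearest to $\rho(\sigma,\tau)$. For balanced $\sigma,\tau$ this point is $\rho(\sigma,\tau)+o(1)$.

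Consider functions of a probability measure $\mu$ on $[k]^n$ and a point $\sigma^1\in[k]^n$, defined for all $n$, of the form
\begin{equation}\label{eqTest}
\Psi(\mu,\sigma^1)=\int f\dd\mu(\sigma^2)\cdots\dd\mu(\sigma^s),
\end{equation}
with $f$ as in Lemma~\ref{Lem_gadget}. They form an algebra, whose uniform closure $\cA$ is separable. Hence every approximating sequence has a subsequence along which $\Lambda(\Psi)=\lim\E\av{\Psi(\mu,\sigma^1)}$ exists for all $\Psi\in\cA$. We call such a functional $\Lambda$ a {\em limit state}.

Let $\mu^{K,\sigma}$ be the probability measure proportional to $e^{K(\sigma,\tau)}\mu(\tau)$, and set
$$(U_K\Psi)(\mu,\sigma)=\frac{e^{K(\sigma,\sigma)}}{\int e^{K(\sigma,\tau)}\dd\mu(\tau)}\,\Psi(\mu^{K,\sigma},\sigma).$$
The operator $U_K$ is bounded. It maps $\cA$ to itself, because $\cA$ contains the reciprocal of each element that is bounded below by a positive number. The definition gives $U_KU_{K'}=U_{K+K'}$. Further, $K\mapsto U_K\Psi$ is continuous in the uniform norms; this is clear for~\eqref{eqTest} and extends to $\cA$ by density.

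Call $K$ {\em invariant} if there is $c(K)>0$ such that
$$\Lambda(U_K\Psi)=c(K)\Lambda(\Psi)\qquad\text{for all $\Psi\in\cA$ and all limit states $\Lambda$}.$$
Necessarily $c(K)=\Lambda(U_K1)$. By the above, the set $\cK$ of invariant kernels is a closed additive group that contains the constants.

For $i\in[k]$ define $v_i:\cD\to\RR^k$ by $v_i(\rho)(c)=k^2\rho_{ic}-1$. A {\em decorated tree} is a finite tree $T$ with real numbers $g_{x,i}$ for $x\in V(T)$ and $i\in[k]$. It defines a field and a kernel by
$$h_\rho(\tau)=\sum_{x,i}g_{x,i}\,v_i(\rho)(\tau(x)),\qquad K_T(\rho)=\ln Z_\beta(T,h_\rho).$$

\begin{lemma}\label{Lem_KT}
For every decorated tree we have $K_T\in\cK$.
\end{lemma}
\begin{proof}
Let $\ell$ be large. For each $x,i$ with $g_{x,i}\neq0$ choose $\ell'\in\{\ell,\ell+1\}$ such that $g_{x,i}\theta^{-\ell'}>0$, and attach $\lfloor g_{x,i}\theta^{-\ell'}\rfloor$ paths of length $\ell'$ to $x$. Their far ends are terminals, and $a$ gives them the color $i$.

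Suppose that the terminals are colored arbitrarily, and that a fraction $p_{x,i}(c)$ of those in the group $(x,i)$ have the color $c$. If $x$ has the color $c$, then by~\eqref{eqPath} this group contributes the factor
$$\exp\left(g_{x,i}(kp_{x,i}(c)-1)+O(|\theta|^\ell)\right),$$
up to a constant that cancels in~\eqref{eqGadget}. After dropping these constants, $|\ln\psi|$ is bounded uniformly in $\ell$.

Let $\sigma,\tau$ be balanced. The event $\sigma(u)=a$ has probability $k^{-r}+o(1)$. Given this event, the terminals of the group $(x,i)$ are independent and uniform in $\sigma^{-1}(i)$. Under $\tau$ each of them has the color $c$ with probability $k\rho_{ic}(\sigma,\tau)+o(1)$. By Chebyshev's inequality,
$$\E\left[\,\big|\psi(\tau(u))-e^{K_T(\sigma,\tau)}\big|\;\middle|\;\sigma(u)=a\right]\leq\eps_\ell+o(1),$$
where $\eps_\ell\to0$ does not depend on $\sigma,\tau$. Use this with $\sigma=\sigma^1$ in the numerators and the denominators of~\eqref{eqGadget}. For $\Psi$ as in~\eqref{eqTest} we obtain $|\Lambda(U_{K_T}\Psi)-c_\ell\Lambda(\Psi)|\leq C\eps_\ell$, where $C$ does not depend on $\ell$ and $c_\ell=k^r\nu$ depends neither on $\Psi$ nor on $\Lambda$. The choice $\Psi=1$ shows that $c_\ell$ tends to a positive limit, and the lemma follows.
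\end{proof}

\subsection{Trees generate all functions of the overlap}
We regard $R=(k^2\|\rho\|^2-1)/(k-1)$ as a kernel.

\begin{lemma}\label{Lem_universal}
For every continuous $h:[0,1]\to\RR$ we have $h(R)\in\cK$.
\end{lemma}
\begin{proof}
Operations on vectors in $\RR^k$ are coordinatewise, and $[v]=k^{-1}\sum_cv(c)$. For a rooted decorated tree let $\pi_T(\rho)$ be the law of the color of the root under the measure proportional to $\exp(h_\rho-\beta\cH_T)$, and let $w_T=k\pi_T-1$. Let $\cV$ be the closed linear span of the maps $w_T$ in $C(\cD,\RR^k)$. Every $v\in\cV$ satisfies $[v]=0$.

{\em Step 1: if $v,w\in\cV$, then $[vw]\in\cK$.}
Join the roots of $T$ and $T'$ by a path of length $\ell$ whose inner vertices carry $g=0$. By~\eqref{eqPath} the kernel of the new tree is $K_T+K_{T'}+\ln(1+\theta^\ell[w_Tw_{T'}])$, up to a constant. Since $\cK$ is a group, it contains the last term and its multiple by $\lfloor t\theta^{-\ell}\rfloor$, for any real $t$. Letting $\ell\to\infty$ gives $t[w_Tw_{T'}]\in\cK$. Now take sums and limits.

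{\em Step 2: if $v\in\cV$, then $e^v/[e^v]-1\in\cV$.}
By continuity we may assume that $v=\sum_jt_jw_{T_j}$ is a finite sum. Join a new root with $g=0$ to $\lfloor t_j\theta^{-\ell_j}\rfloor$ copies of each $T_j$ by paths of length $\ell_j\in\{\ell,\ell+1\}$, chosen so that $t_j\theta^{-\ell_j}\geq0$. The law of the new root is proportional to $\prod_j(1+\theta^{\ell_j}w_{T_j})^{\lfloor t_j\theta^{-\ell_j}\rfloor}$, which tends to $e^v$ uniformly.

{\em Step 3: if $v,w\in\cV$, then $[v^2]w\in\cV$.}
By Step 2, $\cV$ contains the Taylor coefficients in
$$\frac{e^{tv}}{[e^{tv}]}-1=tv+\frac{t^2}2\left(v^2-[v^2]\right)+\frac{t^3}6\left(v^3-[v^3]-3[v^2]v\right)+O(t^4).$$
Polarizing the second coefficient shows that $\cV$ is closed under the product $v*w=vw-[vw]$. Comparing the third with $(v*v)*v=v^3-[v^3]-[v^2]v$, we find $[v^2]v\in\cV$. Replacing $v$ by $v+tw$ and extracting the coefficient of $t$ gives $[v^2]w+2[vw]v\in\cV$. In addition, $(v*w)*v-(v*v)*w=[v^2]w-[vw]v$ lies in $\cV$. The claim follows.

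Finally, a single decorated vertex shows that $e^{tv_i}/[e^{tv_i}]-1\in\cV$ for all $t$, and so $v_i\in\cV$. As $\sum_i[v_i^2]=k(k-1)R$, Step 3 shows that $\cV$ is closed under multiplication by $R$. By Step 1,
$$tR^j=\sum_i\left[\frac{tR^{j-1}v_i}{k(k-1)}\,v_i\right]\in\cK\qquad\text{for all $j\geq1$ and $t\in\RR$}.$$
The Weierstrass approximation theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop_GG}(1)]
A limit state $\Lambda$ determines the law of a limiting array $(R_{ij})$. For balanced $\sigma,\tau$,
$$R(\sigma,\tau)=\frac1{(k-1)n^2}\sum_{u,v}(k\one\{\sigma(u)=\sigma(v)\}-1)(k\one\{\tau(u)=\tau(v)\}-1)+o(1).$$
So the array is symmetric, exchangeable and positive semidefinite, with unit diagonal.

Let $f$ be a continuous function of $(R_{ij})_{i,j\leq s}$, let $\Psi$ be as in~\eqref{eqTest}, and let $h$ be continuous. By Lemma~\ref{Lem_universal}, $\Lambda(U_{th(R)}\Psi)=c(th(R))\Lambda(\Psi)$ for all $t$. Differentiating at $t=0$ yields
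$$\E\Big[f\cdot\Big(\sum_{l=1}^sh(R_{1l})-s\,h(R_{1,s+1})\Big)\Big]=c'\,\E f,$$
where $c'$ depends neither on $f$ nor on $\Lambda$. The case $f=1$ shows that $c'=h(1)-\E h(R_{12})$. This proves~\eqref{eqGG} for continuous $f,h$, and hence in general. It also shows that the law of $R_{12}$ is the same for all limit states. Now apply Theorem~\ref{Thm_Pan}.
\end{proof}

\section{The cost of an edge and of a vertex}\label{Sec_cavity}

We prove Proposition~\ref{Prop_cavity}. Let $1\leq\beta<\infty$ and $b=b(d,\beta)$.

\subsection{The first part}
Adding the edge $uv$ multiplies $Z_\beta$ by $1-(1-e^{-\beta})x_{uv}$. Therefore the derivative of $n^{-1}\E\ln Z_\beta(G(n,d/n))$ with respect to $d$ is bounded and tends to $-b/2$. This gives the integral formula. The law $\xi_{d,\beta}$ has mean $1/k$. Its variance is $(k-1)k^{-2}\bar\zeta_{d,\beta}$, because $\E[x_{uv}^2]=\E\av{\|\rho(\sigma^1,\sigma^2)\|^2}$. The lower bound on $b$ follows, since the second derivative of $-\ln(1-(1-e^{-\beta})x)$ is at least $(1-1/e)^2$.

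\subsection{The second part}
We use the Aizenman--Sims--Starr scheme~\cite{ASS}. Let $\gamma$ have law $\Po(d)$, let $u_1,\dots,u_\gamma$ be random vertices of $G=G(n,d/n)$, and put
$$Y=-\ln\Big\langle\sum_{c\in[k]}\exp\big(-\beta\,|\{j:\sigma(u_j)=c\}|\big)\Big\rangle\in[-\ln k,\beta\gamma].$$
Passing from $G(n,d/n)$ to $G(n+1,d/n)$ changes $\E\ln Z_\beta$ by $-\E Y+o(1)$. Lowering the edge probability to $d/(n+1)$ then changes it by $db/2+o(1)$. Hence
\begin{equation}\label{eqASS}
\phi_\beta(d)\geq\frac d2b-\limsup_{n\to\infty}\E Y.
\end{equation}
The task is to control the upper tail of $Y$ uniformly in $\beta$.

\begin{lemma}\label{Lem_tail}
For every $\eps>0$ there are $y_0\geq1$ and $\delta>0$ such that if $d\leq\dk+1$, $\beta\geq2y_0$ and $\bar\zeta_{d,\beta}\leq\delta$, then $\limsup_n\E(Y-y_0)_+\leq\eps(1+b)/2$.
\end{lemma}
\begin{proof}
In this proof $C$ depends on $k$ only. For $y\geq1$ let $S(y)$ be the set of the first $\lceil e^y\rceil$ replicas, and let $\omega_y=\omega(S(y))$. If $Y>y$, then the assignments that miss a color on $u_1,\dots,u_\gamma$ have Gibbs mass less than $e^{-y}$. In that case the tuple blocks $S(y)$ with probability at least $1/10$. So Lemma~\ref{Lem_block} gives $\pr[Y>y\mid\gamma]\leq C\gamma^6\E[\omega_y^{-3/2}]$. Since $Y\leq\beta\gamma$, $y_0\leq\beta/2$ and the tail is monotone,
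\begin{equation}\label{eqTail}
\E(Y-y_0)_+\leq\E\Big[2\gamma\int_{y_0}^\beta\pr[Y>y\mid\gamma]\dd y\Big]\leq C\int_{y_0}^\beta\E[\omega_y^{-3/2}]\dd y.
\end{equation}

{\em Long lifetimes.} Let $t\geq1$ be an integer. Add to $G$ the pairs that arrive by time $2t$, and let $D\geq0$ be the resulting decrease of $\ln Z_\beta$. By Lemma~\ref{Lem_stable}(b), $\E D=2tb+o(1)$. The Gibbs mass $w$ of the assignments that survive these pairs is at least $e^{-D}-e^{-\beta}$. By Markov's inequality, for $y\leq\beta$,
$$\pr[\omega_y\leq t]\leq2\pr[\TT(S(y))\leq2t]=2\E(1-w)^{\lceil e^y\rceil}\leq2\E\exp(1-e^{y-D}).$$
Thus $\int_1^\beta\pr[\omega_y\leq t]\dd y\leq2(e\E D+1)\leq11t(1+b)+o(1)$. Apply this with $2t,4t,8t,\dots$ in place of $t$ and sum over the dyadic ranges of $\omega_y$. By dominated convergence,
\begin{equation}\label{eqLong}
\limsup_{n\to\infty}\int_1^\beta\E[\omega_y^{-3/2}\one\{\omega_y>t\}]\dd y\leq Ct^{-1/2}(1+b).
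\end{equation}

{\em Short lifetimes.} A balanced assignment survives the first $3t$ pairs with probability $p+o(1)$, where $p=(1-1/k)^{3t}$. Two balanced assignments with overlap below $q$ both survive with probability at most $p^2(1+q)^{3t}+o(1)$. By the second moment method there are $L$ and $q\in(0,1)$, depending only on $t$ and $k$, with the following property. If $S$ contains $L$ balanced assignments with pairwise overlaps below $q$, then one of them survives with probability at least $1/2$, and so $\omega(S)>t$.

Let $\delta\leq q/4$, so that $m=\zeta_{d,\beta}([0,q/2])\geq1/2$. In the limiting array let $B_r$ be the number of blocks of $[r]$ at level $q/2$. By~\eqref{eqCRP} the index $j+1$ opens a new block with conditional probability at least $1/(2j)$. Hence $\E2^{-B_r}\leq\prod_{j<r}(1-1/(4j))\leq r^{-1/4}$. By the portmanteau theorem,
\begin{equation}\label{eqShort}
\limsup_{n\to\infty}\pr[\omega_y\leq t]\leq\pr[B_{\lceil e^y\rceil}<L]\leq2^Le^{-y/4}.
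\end{equation}

As $\omega_y\geq1$, \eqref{eqTail}--\eqref{eqShort} give $\limsup_n\E(Y-y_0)_+\leq Ct^{-1/2}(1+b)+C2^Le^{-y_0/4}$. Choose first $t$ and then $y_0$.
\end{proof}

Given $\gamma$, the variable $e^{-Y}$ has mean $ke^{-\gamma b_0}+o(1)$ and second moment
$$\E\Big\langle\sum_{c,c'}\big(1-2(1-e^{-\beta})/k+(1-e^{-\beta})^2\rho_{cc'}(\sigma^1,\sigma^2)\big)^\gamma\Big\rangle+o(1).$$
Since $\sum_{c,c'}(\rho_{cc'}-k^{-2})^2\leq R$, the limiting variance tends to $0$ with $\delta$, uniformly in $d$ and $\beta$. The variable $\min\{Y,y_0\}$ is bounded. So after decreasing $\delta$ we have $\limsup_n\E\min\{Y,y_0\}\leq db_0-\ln k+\eps/2$. Now~\eqref{eqASS} and Lemma~\ref{Lem_tail} yield
$$\phi_\beta(d)\geq\alpha_\beta(d)+\left(\frac d2-\eps\right)(b-b_0)-\eps(1+b_0)\geq\alpha_\beta(d)+\frac{b-b_0}4-2\eps.$$
Both claims follow, because $b_0\leq b$, $b_0\leq1$ and $\phi_\beta\leq\alpha_\beta$.\qed

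\section{The clusters}\label{Sec_clusters}

From now on $k$ is large, $\dc<d<\dk$, $\beta=\infty$ and $G=G(n,d/n)$. It is shown in~\cite{BCHRV}, building on~\cite{CV}, that $\E[Z(G(n,t/n))^{1/n}]\to e^{\alpha(t)}$ for $t\leq(2k-1)\ln k-2\ln2-o_k(1)$. Together with $\alpha(d)\geq0$ this gives $d=(2k-1)\ln k-c$ with $-1\leq c\leq2\ln2+o_k(1)$. Consequently,
\begin{equation}\label{eqParam}
2k\alpha(d)=c+o_k(1)\leq1.39,\qquad\ln k<\frac d{2(k-1)}<\kappa:=\frac{dk}{2(k-1)^2}=\ln k+o_k(1).
\end{equation}
We first show that the overlap avoids an interval. Then we show that there is mass on either side of it.

\subsection{The second moment function}
Let $H$ denote entropy. For $\rho\in\cD$ consider the function of Achlioptas and Naor~\cite{AN},
$$f(\rho)=H(\rho)+\frac d2\ln\left(1-\frac2k+\|\rho\|^2\right).$$
The matrix $a=k\rho$ is doubly stochastic. Call $\rho$ {\em far} if all $a_{ij}\leq0.1$, and {\em close} if every row of $a$ has an entry exceeding $0.9$. As in~\cite{CV}, we classify matrices by their number of large entries.

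\begin{lemma}\label{Lem_f}
If $\rho\in\cD$ and $kf(\rho)\geq0.45$, then $\rho$ is far or close.
\end{lemma}
\begin{proof}
Let $\varphi(x)=x\ln(kx)-x+1/k\geq0$ and $\jmath(x)=\varphi(x)-\kappa(x-1/k)^2$. For the $i$th row $a_i$ let $J_i=(1-\|a_i\|^2)\ln k-H(a_i)$. Bounding the logarithm in $f$ by its tangents at $\|a\|^2=1$ and at $\|a\|^2=k$, we obtain from~\eqref{eqParam}
\begin{equation}\label{eqTangents}
kf(\rho)\leq1.39-\sum_{i,j}\jmath(a_{ij}),\qquad kf(\rho)\leq0.7-\sum_iJ_i.
\end{equation}
We need three estimates:
\begin{align}
\jmath(x)&\geq\varphi(x)/20&&\text{for }0\leq x\leq0.9,\label{eqE1}\\
\jmath(x)&\geq x(1-x)\ln k-1-o_k(1)&&\text{for }0.1\leq x\leq1,\label{eqE2}\\
\jmath(x)&\geq(1-o_k(1))/k-x\ln\ln k&&\text{for }0\leq x\leq0.9.\label{eqE3}
\end{align}
On $[0,(\ln k)/k]$, \eqref{eqE1} holds because $\varphi''\geq k/\ln k$. On $[(\ln k)/k,0.9]$ it follows from $0.95(\ln(kx)-1)\geq\kappa x$, which holds at both ends and hence throughout by concavity. The bound~\eqref{eqE2} follows from $x\ln x-x\geq-1$. For $x\geq1/k$ the right side of~\eqref{eqE3} is negative. For $x\leq1/k$ use $\jmath\geq\varphi-\kappa/k^2$ and $\min_x(\varphi(x)+Lx)=(1-e^{-L})/k$.

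Suppose that exactly $s$ entries exceed $0.9$, say $a_{ii}=1-y_i$ for $i\leq s$. If $s=k$, then $\rho$ is close.

{\em Case 1: $s=0$.} By~\eqref{eqE1} and~\eqref{eqE2}, an entry exceeding $0.1$ would make the first bound in~\eqref{eqTangents} negative. So $\rho$ is far.

{\em Case 2: $1\leq s\leq(1-e^{-100})k$.} The first $s$ rows and columns contain $2sk-s^2-s$ further entries, whose sum is at most $2\sum y_i$. Apply~\eqref{eqE2} to the large entries, \eqref{eqE3} to these further ones and~\eqref{eqE1} to the rest. This gives
$$\sum_{i,j}\jmath(a_{ij})\geq s(1-s/k-o_k(1))+(0.9\ln k-2\ln\ln k)\sum_iy_i\geq1-o_k(1).$$
Hence $kf(\rho)\leq0.39+o_k(1)$, a contradiction.

{\em Case 3: $1\leq t=k-s\leq e^{-100}k$.} Let $w_i$ be the sum of the last $t$ entries of $a_i$, so that $\sum_iw_i=t$. For $i>s$, \eqref{eqE1} and $\sum_j\varphi(a_{ij})=\ln k-H(a_i)\geq w_i\ln(k/t)-\ln2$ yield
$$J_i\geq\sum_j\jmath(a_{ij})-\frac{\ln k}k\geq\frac{w_i}{20}\ln(k/t)-1.$$
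For $i\leq s$ and $y=y_i$ we have $1-\|a_i\|^2\geq2y(1-y)$ and $H(a_i)\leq y\ln(2ek/y)-w_i\ln(k/t)$. Therefore
$$J_i\geq w_i\ln(k/t)+y\left(\ln\frac{ky}{2e}-2y\ln k\right)\geq w_i\ln(k/t)-\frac3k.$$
Indeed, the bracket is positive on $[(\ln k)/k,0.1]$ by concavity, and for smaller $y$ we use $y\ln(ky/(2e))\geq-2/k$. Summing, we get $\sum_iJ_i\geq5t-t-3\geq1$. So $f(\rho)<0$, again a contradiction.
\end{proof}

\subsection{Two first moment estimates}
Fix the $o(n)$ term in the definition of `balanced' so that a replica is balanced \whp\ Let $\mathcal E$ be the event that $G$ has $dn/2\pm n^{2/3}$ edges. For balanced $\sigma,\tau$ let $g=1-2/k+\|\rho(\sigma,\tau)\|^2$. Obtain $G^{\sigma,\tau}$ by joining each pair that is bichromatic under both $\sigma$ and $\tau$ with probability $d/(gn)$ independently. Comparing the probabilities of individual graphs, as in the planting argument of~\cite{ACO}, we see that for any $X\geq0$,
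\begin{equation}\label{eqPlant}
\E[X(G)\one_{\mathcal E}\one\{\sigma,\tau\text{ are colorings of }G\}]\leq g^{dn/2}e^{o(n)}\E[X(G^{\sigma,\tau})].
\end{equation}
Recall that $k\alpha(d)\leq0.7$. Hence a property that fails in $G^{\sigma,\sigma}$ with probability at most $e^{-n/k}$ holds for all balanced colorings of $G$ \whp\ The edge probability $p'$ of $G^{\sigma,\sigma}$ satisfies $2k\ln k<np'<3k\ln k$.

A vertex $v$ is {\em free} under $\sigma$ if some color other than $\sigma(v)$ is absent from its neighborhood. Let $\fr(\sigma)$ be the number of free vertices. A set $\Delta$ is {\em loose} if for each $v\in\Delta$ there is a color $j\neq\sigma(v)$ such that all neighbors of $v$ of color $j$ lie in $\Delta$; compare~\cite{Molloy}. Put $x_j(\Delta)=k|\Delta\cap\sigma^{-1}(j)|/n$.

\begin{lemma}\label{Lem_first}
W.h.p.\ every balanced coloring $\sigma$ of $G$ has the following properties.
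\begin{enumerate}
\item $Z(G)\geq2^{\fr(\sigma)-n/(200k)}$.
\item No loose set $\Delta$ satisfies $0.1\leq\max_jx_j(\Delta)\leq0.21$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Call an edge a {\em conflict} if some color is absent from the neighborhoods of both its ends. Let $M=\lceil n/(400k)\rceil$. In a matching of $M$ conflicts, each end has no edge to the at least $0.99n/k$ unmatched vertices of the relevant color. So the expected number of such matchings in $G^{\sigma,\sigma}$ is at most
$$\frac{(n^2kp')^M}{M!}k^{-3.96M}\leq k^{-M/2}\leq e^{-n/k}.$$
If there is none, then $n/(200k)$ vertices cover all conflicts. Choose an absent color for each remaining free vertex. Any subset of these vertices can be switched to their chosen colors.

(2) A given $\Delta$ is loose in $G^{\sigma,\sigma}$ with probability at most $P^{|\Delta|}e^{o(n)}$, where $P=\sum_jk^{-2(1-x_j)}$. Indeed, the conditions for different $v\in\Delta$ concern disjoint sets of pairs. Thus the expected number of loose sets with given $(x_j)$ is at most
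$$\exp\Big(\frac nk\sum_jx_j\ln(eP/x_j)+o(n)\Big).$$
Let $X=\sum_jx_j$. If $X\geq\sqrt k$, then by concavity and $kP\leq k^{0.42}$ the sum is at most $X\ln(ekP/X)\leq-2$. If $X<\sqrt k$, then $k^{2x_j}\leq1+5x_jk^{0.42}$ gives $P\leq2/k$. Each summand is at most $P$, and the one with the largest $x_j$ is at most $-0.1\ln(k/55)$. So the sum is again at most $-2$. There are only polynomially many vectors $(x_j)$.
\end{proof}

\begin{corollary}\label{Cor_gap}
W.h.p.\ $\rho(\sigma^1,\sigma^2)$ is within $o(1)$ of a matrix that is far or close.
\end{corollary}
\begin{proof}
Let $\sigma,\tau$ be balanced. In $G^{\sigma,\tau}$ a given vertex has no neighbor in $\sigma^{-1}(j)$ with probability at least $e^{-2\kappa-o(1)}$, independently for different $j$. So it is free under $\sigma$ with probability at least $(1-o_k(1))/k$.

Finner's inequality~\cite{Finner} states that $\E\prod_vX_v\leq\prod_v(\E X_v^2)^{1/2}$ if the $X_v\geq0$ are functions of independent variables, each of which affects at most two of them. Each pair of vertices affects the freedom of its two ends only. Hence in $G^{\sigma,\tau}$,
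$$\E\,4^{-\fr(\sigma)}\leq\exp\left(-\left(\frac{15}{32}-o_k(1)\right)\frac nk\right).$$
If Lemma~\ref{Lem_first}(1) applies, then two replicas equal a given pair $(\sigma,\tau)$ of colorings with probability $Z^{-2}\leq4^{-\fr(\sigma)+n/(200k)}$. There are at most $e^{nH(\rho)}$ pairs with a given overlap matrix $\rho$. By~\eqref{eqPlant}, outside an event of probability $o(1)$ each $\rho$ therefore occurs with probability at most $\exp(n(f(\rho)-0.46/k)+o(n))$. Sum over the polynomially many $\rho$ and apply Lemma~\ref{Lem_f}.
\end{proof}

Far matrices have $R\leq0.1$, and close ones have $R\geq0.8$. Thus $\zeta_d((0.1,0.8))=0$, and \whp
\begin{equation}\label{eqSame}
\sigma^2\in\cC^*(G,\sigma^1)\quad\text{iff}\quad R(\sigma^1,\sigma^2)>1/2.
\end{equation}
We define $m(d)=\zeta_d([0,1/2])$.

\subsection{Both cases occur}

\begin{lemma}\label{Lem_mpos}
We have $m(d)>0$.
\end{lemma}
\begin{proof}
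By~\eqref{eqLip} and Proposition~\ref{Prop_cavity}(1) there are $d_\beta\in[d,d+1/\beta]$ such that $b(d_\beta,\beta)$ stays bounded and $\phi_\beta(d_\beta)\to\phi(d)$ as $\beta\to\infty$. Corollary~\ref{Cor_cont} and Fatou's lemma give $-\int\ln(1-x)\dd\xi_{d,\infty}(x)<\infty$. In particular, $\xi_{d,\infty}(\{1\})=0$.

Suppose that $m(d)=0$, and fix $r$. By Corollary~\ref{Cor_gap}, \whp\ we can permute the colors of each of $\sigma^2,\dots,\sigma^r$ so that it differs from $\sigma^1$ on at most $0.11n/k$ vertices of each color class of $\sigma^1$. Let $\Delta_l$ be the set of vertices on which $\sigma^1,\dots,\sigma^l$ do not all agree. It is loose for $\sigma^1$: if $\sigma^i(v)=j\neq\sigma^1(v)$, then $\sigma^i$ differs from $\sigma^1$ at all neighbors $w$ of $v$ with $\sigma^1(w)=j$.

We have $\Delta_1=\emptyset$, and each $x_j(\Delta_l)$ grows by at most $0.11$ per step. By Lemma~\ref{Lem_first}(2), $x_j(\Delta_r)<0.1$ for all $j$. So two random vertices have equal colors in each of the $r$ replicas with probability at least $0.81/k-o(1)$. Hence $\int x^r\dd\xi_{d,\infty}(x)\geq0.81/k$ for all $r$, a contradiction.
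\end{proof}

\begin{lemma}\label{Lem_mless}
We have $m(d)<1$.
\end{lemma}
\begin{proof}
Suppose that $m(d)=1$. Put $\bar a_{ij}=k\rho_{ij}(\sigma^1,\sigma^2)-1/k$ and $\chi=(k-1)\bar\zeta_{d,\infty}$. By Corollary~\ref{Cor_gap}, $\bar a_{ij}\leq0.1$ for all $i,j$ \whp\ Moreover, $\sum\bar a_{ij}=0$ and $\sum\bar a_{ij}^2=(k-1)R$. By symmetry, for the vertex $v=n$,
\begin{equation}\label{eqChi}
\chi=k\,\E\av{\bar a_{\sigma^1(v),\sigma^2(v)}}+o(1).
\end{equation}

Let $\av\cdot'$ refer to $G-v$; by Lemma~\ref{Lem_stable}(c) our findings on the overlaps apply to this graph as well. Let $\gamma$ be the degree of $v$, and set
$$\psi_c(\sigma)=\frac{\one\{\text{no neighbor of $v$ has the color }c\}}{k(1-1/k)^\gamma},\qquad\psi=\sum_c\psi_c,\qquad B=k\sum_{c,c'}\av{\bar a_{cc'}\psi_c(\sigma^1)\psi_{c'}(\sigma^2)}'.$$
If $\av\psi'\geq1/2$, then $k\av{\bar a_{\sigma^1(v),\sigma^2(v)}}=B/(\av\psi')^2+o(1)$. In any case this quantity is at most $k+o(1)$. Since the replicas are balanced,
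$$B=\frac{k^2}n\sum_{w\neq v}\Big(\Big\langle\sum_c(\one\{\sigma(w)=c\}-1/k)\psi_c(\sigma)\Big\rangle'\Big)^2+o(1)\geq-o(1).$$
All these errors tend to $0$ in $L^1$, and $\E\av\psi'=1+o(1)$. Thus~\eqref{eqChi} and Chebyshev's inequality give
$$\chi\leq4\E B+4k\left(\E[(\av\psi')^2]-1\right)+o(1).$$

For balanced $\sigma^1,\sigma^2$, the average of $\psi_c(\sigma^1)\psi_{c'}(\sigma^2)$ over the neighborhood of $v$ is
$$k^{-2}\,\E\left(\frac{1-2/k+\rho_{cc'}}{(1-1/k)^2}\right)^\gamma+o(1)=k^{-2}\exp(2\kappa\bar a_{cc'})+o(1).$$
For $z\leq0.2\kappa$ we have $|e^z-1|\leq2k^{0.2}|z|$ and $e^z-1-z\leq k^{0.2}z^2$. Using $\sum\bar a_{cc'}=0$, we obtain
$$\E B\leq4\kappa k^{-0.8}\chi+o(1),\qquad\E[(\av\psi')^2]-1\leq4\kappa^2k^{-1.8}\chi+o(1).$$
Hence $\chi\leq16(\kappa+\kappa^2)k^{-0.8}\chi$, which forces $\chi=0$. This contradicts Theorem~\ref{Thm_main}(iii).
\end{proof}

\subsection{Proof of Theorem~\ref{Thm_clusters}}
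By Lemmas~\ref{Lem_mpos} and~\ref{Lem_mless} we have $0<m(d)<1$. Since $1/2$ is never an atom of $\zeta_d$, the function $m$ inherits continuity from $\zeta_d$, and $m(d)\to1$ as $d\searrow\dc$. Corollary~\ref{Cor_PD} with $q=1/2$ provides a partition that satisfies (ii), and~\eqref{eqSame} shows that it satisfies (i).

For balanced $\sigma$ the $k!$ images of $\cC(G,\sigma)$ are disjoint. So the $r$th moment of $k!\,|\cC(G,\sigma^1)|/Z$ is, up to $o(1)$, the probability that $\sigma^2,\dots,\sigma^{r+1}\in\cC^*(G,\sigma^1)$. By~\eqref{eqCRP} and~\eqref{eqSame} it tends to $\prod_{j=1}^r(j-m(d))/j$, which is the $r$th moment of $\mathrm{Beta}(1-m(d),m(d))$.\qed

\begin{thebibliography}{99}
\bibitem{ACO} D.~Achlioptas, A.~Coja-Oghlan: Algorithmic barriers from phase transitions. Proc.\ 49th FOCS (2008).
\bibitem{AF} D.~Achlioptas, E.~Friedgut: A sharp threshold for $k$-colorability. Random Structures Algorithms {\bf14} (1999).
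\bibitem{AM} D.~Achlioptas, C.~Moore: Almost all graphs with average degree 4 are 3-colorable. J.\ Comput.\ System Sci.\ {\bf67} (2003).
\bibitem{AN} D.~Achlioptas, A.~Naor: The two possible values of the chromatic number of a random graph. Ann.\ of Math.\ {\bf162} (2005).
\bibitem{AC} M.~Aizenman, P.~Contucci: On the stability of the quenched state in mean-field spin-glass models. J.\ Stat.\ Phys.\ {\bf92} (1998).
\bibitem{ASS} M.~Aizenman, R.~Sims, S.~Starr: Extended variational principle for the Sherrington--Kirkpatrick spin-glass model. Phys.\ Rev.\ B {\bf68} (2003).
\bibitem{ALWZ} R.~Alweiss, S.~Lovett, K.~Wu, J.~Zhang: Improved bounds for the sunflower lemma. Ann.\ of Math.\ {\bf194} (2021).
\bibitem{BCHRV} V.~Bapst, A.~Coja-Oghlan, S.~Hetterich, F.~Ra\ss mann, D.~Vilenchik: The condensation phase transition in random graph coloring. arXiv:1404.5513.
\bibitem{BGT} M.~Bayati, D.~Gamarnik, P.~Tetali: Combinatorial approach to the interpolation method and scaling limits in sparse random graphs. Ann.\ Probab.\ {\bf41} (2013).
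\bibitem{Carenini} G.~Carenini: A polynomial scaling window for random $k$-SAT and a proof of the satisfiability conjecture. ECCC TR26-229 (2026).
\bibitem{CEJ} A.~Coja-Oghlan, C.~Efthymiou, N.~Jaafari: Local convergence of random graph colorings. arXiv:1501.06301.
\bibitem{CKM} A.~Coja-Oghlan, T.~Kapetanopoulos, N.~M\"uller: The replica symmetric phase of random constraint satisfaction problems. arXiv:1802.09311.
\bibitem{CKPZ} A.~Coja-Oghlan, F.~Krzakala, W.~Perkins, L.~Zdeborov\'a: Information-theoretic thresholds from the cavity method. Adv.\ Math.\ {\bf333} (2018).
\bibitem{CV} A.~Coja-Oghlan, D.~Vilenchik: Chasing the $k$-colorability threshold. Proc.\ 54th FOCS (2013).
\bibitem{CZ} A.~Coja-Oghlan, L.~Zdeborov\'a: The condensation transition in random hypergraph 2-coloring. Proc.\ 23rd SODA (2012).
\bibitem{CDGS} P.~Contucci, S.~Dommers, C.~Giardin\`a, S.~Starr: Antiferromagnetic Potts model on the Erd\H os--R\'enyi random graph. Comm.\ Math.\ Phys.\ {\bf323} (2013).
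\bibitem{Finner} H.~Finner: A generalization of H\"older's inequality and some probability inequalities. Ann.\ Probab.\ {\bf20} (1992).
\bibitem{GG} S.~Ghirlanda, F.~Guerra: General properties of overlap probability distributions in disordered spin systems. Towards Parisi ultrametricity. J.\ Phys.\ A {\bf31} (1998).
\bibitem{pnas} F.~Krzakala, A.~Montanari, F.~Ricci-Tersenghi, G.~Semerjian, L.~Zdeborov\'a: Gibbs states and the set of solutions of random constraint satisfaction problems. Proc.\ Natl.\ Acad.\ Sci.\ {\bf104} (2007).
\bibitem{Molloy} M.~Molloy: The freezing threshold for $k$-colourings of a random graph. Proc.\ 44th STOC (2012).
\bibitem{NSS} D.~Nam, A.~Sly, Y.~Sohn: One-step replica symmetry breaking of random regular NAE-SAT I, II. arXiv:2011.14270, arXiv:2112.00152.
\bibitem{OpenAI} OpenAI: Computing the random 3-SAT threshold. Preprint (2026), github.com/openai/math.
\bibitem{Pultra} D.~Panchenko: The Parisi ultrametricity conjecture. Ann.\ of Math.\ {\bf177} (2013).
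\bibitem{Pbook} D.~Panchenko: The Sherrington--Kirkpatrick model. Springer (2013).
\bibitem{PPotts} D.~Panchenko: The M\'ezard--Parisi formula for diluted Potts models. arXiv:2611.20345.
\bibitem{PSAT} D.~Panchenko: The satisfiability threshold for random $K$-SAT and the zero-temperature M\'ezard--Parisi formula. arXiv:2611.35973.
\bibitem{Pitman} J.~Pitman: Combinatorial stochastic processes. Lecture Notes in Mathematics {\bf1875}, Springer (2006).
\bibitem{Salez} J.~Salez: The interpolation method for random graphs with prescribed degrees. Combin.\ Probab.\ Comput.\ {\bf25} (2016).
\bibitem{SS} A.~Sly, Y.~Sohn: Local geometry of NAE-SAT solutions in the condensation regime. arXiv:2305.17334.
\bibitem{SSZ} A.~Sly, N.~Sun, Y.~Zhang: The number of solutions for random regular NAE-SAT. arXiv:1604.08546.
\bibitem{Zakharov} P.~Zakharov: Threshold existence for random NAE-$k$-SAT and random hypergraph $2$-colourability. arXiv:2611.01338.
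\bibitem{ZK} L.~Zdeborov\'a, F.~Krzakala: Phase transitions in the coloring of random graphs. Phys.\ Rev.\ E {\bf76} (2007).
\end{thebibliography}

\end{document}
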